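\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fB}{\mathfrak B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
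\newcommand{\IC}{\on{IC}}
\newcommand{\CC}{\on{CC}}
\newcommand{\Perv}{\on{Perv}}
\newcommand{\ch}{\on{ch}}
\newcommand{\st}{\on{st}}
\newcommand{\I}{\mathrm I}
\newcommand{\II}{\mathrm{II}}

\begin{document}

\title[The explicit Springer correspondence in split type $A$]{The explicit Springer correspondence for the split symmetric pair in type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Fourier transform of every nilpotent orbital complex for the symmetric pair $(\mathrm{SL}(N),\mathrm{SO}(N))$. This proves a conjecture of Chen, Vilonen and Xue, and it also matches the local systems for which they made no prediction. We find the characteristic cycles of these complexes and the Euler characteristics of their stalks. Finally, we lift the correspondence to an equivalence between equivariant perverse sheaves on the nilpotent cone and modules over an explicit Schur algebra at $q=-1$.
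\end{abstract}

\maketitle

\section{Introduction}

In this paper we make the Springer correspondence for $(\mathrm{SL}(N),\mathrm{SO}(N))$ explicit. A nilpotent orbital complex is a simple equivariant perverse sheaf on the cone of nilpotent symmetric matrices. Chen, Vilonen and Xue \cite[Theorem 4.1]{CVX} classified the Fourier transforms of these complexes by triples $(\nu;\mu^1,\mu^2)$. Here $\nu$ labels a representation of a symmetric group, and $\mu^1,\mu^2$ label simple modules of Hecke algebras at $q=-1$. Their proof ends with a counting argument, so it does not say which orbit and local system belong to a given triple. Their Conjecture 7.1 predicts the orbit, and the triple of the trivial local system. Special cases are proved in \cite{CVX1,CVX2}. The classification was later extended to other symmetric pairs \cite{VX1,VX2}, but to our knowledge the conjecture has remained open.

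Our main result, Theorem~\ref{main}, gives the whole bijection. It is simplest for the group $\mathrm O(N)$. The triple $(\nu;\mu^1,\mu^2)$ corresponds to the orbit of Jordan type
\[
\lambda=2\nu'+(\mu^1)'+(\mu^2)',
\]
with the local system on which the sign change of the $i$-th Jordan block acts by
\[
(-1)^{(\mu^2)'_i+\sum_{j\le\lambda_i}(N-\lambda'_j)}.
\]
Corollary~\ref{so} gives the statement for $\mathrm{SO}(N)$, including the labels $\I$ and $\II$, and proves the conjecture.

We then go beyond the bijection. The characteristic cycle of each nilpotent orbital complex is a product of irreducible characters, of the shape found in Steinberg's tensor product theorem (Theorem~\ref{char}). Expanding this product in Hall--Littlewood functions at $-1$ gives the Euler characteristics of all stalks, with the action of the component groups (Theorem~\ref{stalks}). We do not determine the degrees in which the stalks live. Lastly, the whole abelian category of equivariant perverse sheaves on the nilpotent cone is the module category of an explicit finite-dimensional algebra (Theorem~\ref{equiv}).

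The proofs rest on one observation. In type $A$, the conormal bundle of every nilpotent orbit contains regular covectors. Hence the characteristic cycle of a nilpotent orbital complex can be read off from the restriction of its Fourier transform to a Kostant section. That restriction is a perverse sheaf on the symmetric product of $\bC$, and such sheaves were described by Kapranov and Schechtman \cite{KS1,KS2,KS3}. To recover the local system we apply the same argument to traces of involutions. We use the classification in \cite{CVX} and the nearby cycle theorem of \cite{GVX} as inputs.

Let us mention some related work. The use of conormal varieties to locate supports of Fourier transforms is standard; see the dual strata of \cite{VX1}. McGerty \cite{McG} studied characteristic cycles in the setting of rational Cherednik algebras. Mautner \cite{Mau} realized the classical Schur algebra by modular perverse sheaves on the nilpotent cone of $\mathfrak{gl}_N$. For other approaches to equivariant sheaves attached to symmetric pairs, through spirals and loop spaces, see \cite{LY,CY,Ch}.

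Sections~\ref{sec-pre} and~\ref{sec-sym} contain preliminaries on the symmetric pair and on symmetric products. In Section~\ref{sec-FT} we determine the correspondence and the characteristic cycles. Section~\ref{sec-stalks} treats stalks, and Section~\ref{sec-cat} the equivalence of categories.

\section{Preliminaries}\label{sec-pre}

\subsection{Notations}
Varieties and coefficients are complex. For a partition $\lambda$ we write $\lambda'$ for its transpose, $\ell(\lambda)$ for its length and $n(\lambda)=\sum_{i<k}\min(\lambda_i,\lambda_k)$. The dominance order is $\trianglelefteq$. Compositions have positive parts, and $S_\alpha$ is the Young subgroup of a composition $\alpha$.

For symmetric functions we follow \cite{Mac}. We write $\mathsf S$ for the ring automorphism $p_k\mapsto-p_k$, so that $\mathsf S s_\nu=(-1)^{|\nu|}s_{\nu'}$. If $u,v$ are two sets of variables, $F(u,v)$ means $F$ evaluated on their union, and $u^2$ is the set of squares.

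Characteristic cycles $\CC$ of complexes and of constructible functions are normalized to be effective on perverse sheaves. The Fourier transform of a conic complex $\cF$ on a vector space $E$ has stalks
\begin{equation}\label{FT}
(\fF\cF)_y=R\Gamma_c(\{x\mid \on{Re}\langle x,y\rangle\le0\},\cF)[\dim E].
\end{equation}
It preserves perversity, singular supports and characteristic cycles \cite{Br,KaS}.

\subsection{The split symmetric pair}
Let $V$ be a non-degenerate quadratic space of dimension $N$. Put $K=K_N=\mathrm O(V)$ and $K^0=\mathrm{SO}(V)$. Let $\fp=\fp_N$ be the space of self-adjoint operators, with the trace form. Let $\fg_1\subset\fp$ be the traceless operators and $\cN_1$ the nilpotent ones. For sheaves on $\cN_1$, the Fourier transforms on $\fp$ and on $\fg_1$ differ by a constant factor along the scalars, which we ignore.

The $K$-orbits $\cO_\lambda\subset\cN_1$ are indexed by Jordan types, and $\dim\cO_\lambda=\binom N2-n(\lambda)$. For $x\in\cO_\lambda$, the space $V$ is an orthogonal sum of Jordan blocks. Let $g_i\in Z_K(x)$ be $-1$ on the block of size $\lambda_i$ and $1$ on the others. The component group of $Z_K(x)$ is the elementary abelian $2$-group generated by the $g_i$, subject only to $g_i=g_k$ when $\lambda_i=\lambda_k$. We identify irreducible $K$-equivariant local systems $\cE$ on $\cO_\lambda$ with characters of this group.

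\subsection{Hecke algebras}
Let $\sigma_i$ be the generators of the braid group $B_N$. Put $T_i=-\sigma_i$, define $T_w$ for $w\in S_N$ by reduced words, and set
\[
\Theta_\alpha=\sum_{w\in S_\alpha}T_w .
\]
The Hecke algebra at $q=-1$ is $\cH_N=\bC[B_N]/\langle(\sigma_i-1)^2\rangle$. Its simple modules $D_\mu$ are indexed by partitions $\mu$ with distinct parts, as in \cite{DJ,CVX}. Define
\[
L_\mu=\sum_\alpha\dim(\Theta_\alpha D_\mu)\,m_\alpha ,
\]
the sum being over partitions. This is the character of a simple module of the $q$-Schur algebra at $q=-1$; these characters are computed in \cite{VV}. We need only
\begin{equation}\label{hw}
L_\mu=m_{\mu'}+(\text{terms }m_\alpha\text{ with }\alpha\lhd\mu').
\end{equation}
Indeed, at $q=-1$ the element $\Theta_\alpha$ is the antisymmetrizer $y_\alpha$ of \cite{DJ}. By \cite[\S4]{DJ}, $y_\alpha$ kills the Specht module $S^\mu$ unless $\alpha\trianglelefteq\mu'$. When $\mu$ has distinct parts, the image of $y_{\mu'}$ on $S^\mu$ is a line that generates $S^\mu$, so it survives in the quotient $D_\mu$.

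\subsection{The regular locus}\label{ssec-reg}
Let $X_N$ be the space of monic polynomials of degree $N$, or equivalently of effective divisors on $\bC$. It is stratified by the sets $X^\alpha$ of polynomials with root multiplicities $\alpha$. For $U\subset\bC$, let $X_N(U)$ consist of the divisors supported in $U$.

For $f\in X_N$, give $V_f=\bC[z]/(f)$ the form $(a,b)=\sum\on{Res}(ab\,dz/f)$. Its Gram matrix is anti-triangular with ones on the antidiagonal, so there are isometries $V_f\cong V$ depending polynomially on $f$. Multiplication by $z$ then defines a section $\kappa:X_N\to\fp^{reg}$ of the characteristic polynomial, where $\fp^{reg}$ is the set of cyclic operators. Any two such sections are conjugate, because the universal divisor over $X_N$ is an affine space. Thus $\kappa$ is a Kostant section, and we use it to write $\pi_1^K(\fp^{rs})=\{\pm1\}^N\rtimes B_N$.

The map $K\times X_N\to\fp^{reg}$ is \'etale and surjective. The stabilizer $J_f$ of $\kappa(f)$ is the group of $\pm1$-valued functions on the roots of $f$. These groups form an \'etale group scheme $J$ over $X_N$. So $\kappa^*[-\dim K]$ identifies $K$-equivariant perverse sheaves on $\fp^{reg}$ with $J$-equivariant perverse sheaves on $X_N$.

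Let $\Lambda_\alpha^\circ$ be the set of commuting pairs $(x,y)\in\fp\times\fp^{reg}$ such that the generalized eigenspaces of $y$ have dimensions $\alpha_i$ and $x$ is regular nilpotent on each of them. Let $\Lambda_\alpha$ be its closure. The set $\Lambda^\circ_\alpha$ is $K$-stable of dimension $\dim\fp$. It lies in the conormal bundle $\{(x,y)\mid x\in\cO_\alpha,\ [x,y]=0\}$, whose components are permuted transitively by $K$. On the other hand, identify $T_f^*X_N$ with $\bC[z]/(f)$ by matching $d\on{tr}\varphi(y)$ with $\varphi'$. The conormal space to the stratum of $f$ is then the nilradical. We conclude:
\begin{equation}\label{conormal}
\begin{gathered}
\Lambda_\alpha\text{ is the conormal variety of $\cO_\alpha$ in the variable $x$,}\\
\text{and of the preimage of $X^\alpha$ in $\fp^{reg}$ in the variable $y$.}
\end{gathered}
\end{equation}
In particular, for $\cF\in\Perv_K(\cN_1)$ the $J$-equivariant perverse sheaf
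\[
\cG_\cF=\kappa^*\fF\cF[-\dim K]
\]
is constructible for the strata $X^\alpha$, and it is non-zero if $\cF\ne0$.

\subsection{The sheaves attached to triples}\label{ssec-triples}
Let $\widetilde\Sigma_N$ be the set of ordered triples of partitions $(\nu;\mu^1,\mu^2)$ such that $\mu^1,\mu^2$ have distinct parts and $2|\nu|+|\mu^1|+|\mu^2|=N$. Let $\rho_\nu$ be the irreducible representation of $S_m$, $m=|\nu|$, with $\rho_{(m)}$ trivial. For a $B_k$-module $M$, write $\IC(M)$ for the intermediate extension to $X_k$ of the corresponding local system. Using the finite map $a(f_0,f_1,f_2)=f_0^2f_1f_2$, put
\begin{equation}\label{G}
\cG(\nu;\mu^1,\mu^2)=a_*\big(\IC(\rho_\nu)\boxtimes\IC(D_{\mu^1})\boxtimes\IC(D_{\mu^2})\big).
\end{equation}
We let $t\in J$ act by the product of its values at the roots of $f_2$, counted with multiplicity. This is a simple $J$-equivariant perverse sheaf. Let $\cA(\nu;\mu^1,\mu^2)$ be the corresponding simple $K$-equivariant perverse sheaf on $\fp$.

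Let us compare with \cite[\S4]{CVX}. Consider a regular $y$ with $m$ double eigenvalues and all others simple. It has a unique stable isotropic subspace $W$ of dimension $m$. The local system $\cT(\nu;\mu^1,\mu^2)$ of \cite{CVX} is the pull-back of $\rho_\nu\boxtimes V_{\mu^1,\mu^2}$ under $y\mapsto(y|_W,y|_{W^\perp/W})$. Here $V_{\mu^1,\mu^2}$ is induced from $D_{\mu^1}\otimes D_{\mu^2}$, with pure braids between the two groups of strands acting trivially. For $y=\kappa(f_0^2f)$ we have $W=f_0fV_{f_0^2f}\cong\bC[z]/(f_0)$, and multiplication by $f_0$ is an isometry $V_f\to W^\perp/W$. Hence $\kappa^*\cT$ is the generic local system of \eqref{G}.

So the restriction of $\cA(\nu;\mu^1,\mu^2)$ to $K^0$ is the sheaf $\IC(\fg_1^m,\cT(\nu;\mu^1,\mu^2))$ of \cite{CVX} if $\mu^1\ne\mu^2$. If $\mu^1=\mu^2$, it is the sum of the two sheaves labelled $\I$ and $\II$. By \cite[Theorem 4.1]{CVX},
\begin{equation}\label{input}
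\cA(\nu;\mu^1,\mu^2)\text{ is the Fourier transform of a simple object of }\Perv_K(\cN_1).
\end{equation}

\section{Perverse sheaves on symmetric products}\label{sec-sym}

\subsection{The theorem of Kapranov and Schechtman}
Let $\fB$ be the linear braided monoidal category generated by a graded bialgebra whose degree zero part is the unit object. Its objects are compositions $\alpha$, pictured as strands of thickness $\alpha_i$. Its morphisms are generated by merges $\nabla_{a,b}$, splits $\Delta_{a,b}$ and braidings $R_{a,b}^{\pm1}$. The relations are associativity, coassociativity, the axioms of a braiding, and
\begin{equation}\label{bialg}
\Delta_{c,d}\nabla_{a,b}=\sum(\nabla_{i,k}\otimes\nabla_{j,l})(1\otimes R_{j,k}\otimes1)(\Delta_{i,j}\otimes\Delta_{k,l}).
\end{equation}
The sum is over $i+j=a$, $k+l=b$, $i+k=c$, $j+l=d$. Let $\fB_N$ be the full subcategory on the compositions of $N$.

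\begin{theorem}[{\cite[Theorem 1.3]{KS3}}]\label{KS}
There is an equivalence $\cG\mapsto(\Phi_\alpha(\cG))_\alpha$ from perverse sheaves on $X_N$, constructible for the strata $X^\alpha$, to functors from $\fB_N$ to finite-dimensional vector spaces.
\end{theorem}

We use the following features of the construction; see \cite{KS2} and \cite[\S1, in particular Remark 1.4]{KS3}.
\begin{enumerate}
\item[(a)] The complex $R\Gamma_{X_N(\bR)}\cG$ is concentrated in degree zero, and $\Phi_\alpha(\cG)$ is its stalk at a divisor $\sum\alpha_ic_i$ with $c_1<c_2<\cdots$.
\item[(b)] Up to sign, a braiding acts by the monodromy that exchanges two adjacent points. On $\Phi_{(1^N)}(\cG)$ the $i$-th braiding is $T_i=-\sigma_i$.
\item[(c)] For disjoint discs $U_i$, restriction of sheaves to $\prod X_{N_i}(U_i)$ corresponds to restriction of functors along $\otimes:\prod\fB_{N_i}\to\fB_N$. External products of sheaves correspond to tensor products of functors.
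\end{enumerate}

The next lemma is the analogue for a single sheaf of the description of Nichols algebras in \cite[Theorem 3.3.3]{KS1}.

\begin{lemma}\label{nichols}
For a finite-dimensional $B_N$-module $M$, the total split identifies $\Phi_\alpha(\IC(M))$ with $\Theta_\alpha M\subset M$. The total merge becomes $\Theta_\alpha:M\to\Theta_\alpha M$.
\end{lemma}

\begin{proof}
By \eqref{bialg} and naturality of the braiding, every morphism of $\fB_N$ is a linear combination of composites of splits, then a braid, then merges. So the images of the total merges $\Phi_{(1^N)}\to\Phi_\alpha$ form a subfunctor, and so do the kernels of the total splits $\Phi_\alpha\to\Phi_{(1^N)}$. An intermediate extension has no subobject or quotient supported off the open stratum. Hence the merges are surjective and the splits are injective. Their composite is $\Theta_\alpha$, by iterating \eqref{bialg}.
\end{proof}

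\subsection{Characteristic cycles}
For a function $\varphi$ on $X_N$ that is constant on strata, put $\st\varphi=\sum_\alpha\varphi(X^\alpha)m_\alpha$. Let $c_\alpha(\varphi)$ be the multiplicity of the conormal variety of $X^\alpha$ in $\CC(\varphi)$. For a complex $\cG$ we apply this notation to its stalkwise Euler characteristic.

\begin{lemma}\label{index}
We have $\sum_\alpha c_\alpha(\varphi)m_\alpha=\mathsf S(\st\varphi)$. If $\cG$ is perverse, then $c_\alpha(\cG)=\dim\Phi_\alpha(\cG)$.
\end{lemma}

\begin{proof}
Let $f=\prod(z-c_i)^{\alpha_i}\in X^\alpha$. Near $f$, let $h$ be the sum of $(r-c_i)^2$ over all $i$ and all roots $r$ near $c_i$. The restriction of $h$ to $X^\alpha$ has a non-degenerate critical point at $f$, and $dh_f\in\bC[z]/(f)$ acts with Jordan type $\alpha$. Elements of the conormal variety of $X^\beta$ act with Jordan type $\trianglelefteq\beta$, and a stratum $X^\beta\neq X^\alpha$ adjacent to $f$ has $\beta\lhd\alpha$. So $dh_f$ is a generic conormal vector. Thus $c_\alpha$ of a perverse sheaf is the dimension of its vanishing cycles for $h$ at $f$.

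Apply this to $\pi_*\bC[\ell]$, where $\pi:\bC^\ell\to X_N$ is $(z_j)\mapsto\sum\mu_jz_j$ for a partition $\mu$ of length $\ell$. The number of points of $\pi^{-1}(f)$ is the coefficient of $m_\alpha$ in $p_\mu$, and $h\circ\pi$ has a non-degenerate critical point at each of them. So $\sum c_\alpha m_\alpha=p_\mu$, while $\st=(-1)^\ell p_\mu$. The $p_\mu$ form a basis, which proves the first assertion.

The neighbourhood of $f$ in $X_N(\bR)$ has one cell of dimension $\ell(\beta)$ for each composition $\beta$ refining $\alpha$. By (a) and Verdier duality,
\[
\dim\Phi_\alpha(\cG)=\sum_\beta(-1)^{\ell(\beta)}\chi(\cG|_{X^\beta}),
\]
where the last term is the Euler characteristic of a stalk. Since $\mathsf Sh_\alpha=\sum_\beta(-1)^{\ell(\beta)}h_\beta$, this sum is $\langle\st\cG,\mathsf Sh_\alpha\rangle=\langle \mathsf S\st\cG,h_\alpha\rangle=c_\alpha(\cG)$.
\end{proof}

Characteristic cycles are multiplicative for external products. So the lemma also holds on products of the spaces $X_k$, with $\mathsf S$ applied in each set of variables.

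\section{Fourier transform of nilpotent orbital complexes}\label{sec-FT}

To a triple $(\nu;\mu^1,\mu^2)\in\widetilde\Sigma_N$ we attach the pair $(\lambda,\cE)$ given by
\begin{equation}\label{match}
\lambda=2\nu'+(\mu^1)'+(\mu^2)',\qquad
\cE(g_i)=(-1)^{(\mu^2)'_i+\sum_{j\le\lambda_i}(N-\lambda'_j)}.
\end{equation}
The first formula says that $\lambda'=\nu\cup\nu\cup\mu^1\cup\mu^2$.

This map is a bijection onto the set of all pairs. To invert it, write $\cE(g_i)=(-1)^{\epsilon_i}$, with $\epsilon_i=0$ for $i>\ell(\lambda)$. Let $d_i=\lambda_i-\lambda_{i+1}$, which is the multiplicity of $i$ in $\lambda'$. Taking differences shows that \eqref{match} is equivalent to
\begin{equation}\label{inverse}
\begin{aligned}
i\text{ is a part of }\mu^2&\iff \epsilon_i+\epsilon_{i+1}+(N-i)d_i\text{ is odd},\\
i\text{ is a part of }\mu^1&\iff \epsilon_i+\epsilon_{i+1}+(N-i+1)d_i\text{ is odd},
\end{aligned}
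\end{equation}
with $\nu$ consisting of half of the remaining parts of $\lambda'$. These rules define a triple for every $(\lambda,\cE)$, because $d_i=0$ implies $\epsilon_i=\epsilon_{i+1}$.

\begin{theorem}\label{main}
If $(\lambda,\cE)$ and $(\nu;\mu^1,\mu^2)$ are related by \eqref{match}, then
\[
\fF\,\IC(\cO_\lambda,\cE)\cong\cA(\nu;\mu^1,\mu^2).
\]
\end{theorem}

We prove this together with a formula for characteristic cycles. Let $g\in K$ have eigenvalues $1$ and $-1$ with multiplicities $p$ and $q$, so that $\fp^g=\fp_p\times\fp_q$. For an equivariant complex $\cF$ and $x\in\fp^g$, put
\[
\tau_g\cF(x)=\sum_i(-1)^i\on{tr}(g,H^i(\cF)_x).
\]
For $\cF\in\Perv_K(\cN_1)$ write $\CC(\tau_g\cF)=\sum c_{\alpha,\beta}(\cF)[\Lambda_\alpha\times\Lambda_\beta]$, where $|\alpha|=p$ and $|\beta|=q$. Summing over all $p+q=N$, define the \emph{character}
\[
\ch\cF=\sum_{\alpha,\beta}c_{\alpha,\beta}(\cF)\,m_\alpha(u)\,m_\beta(v).
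\]

\begin{theorem}\label{char}
In the notation of Theorem~\ref{main},
\begin{equation}\label{chformula}
\ch\IC(\cO_\lambda,\cE)=s_{\nu'}(u^2,v^2)\,L_{\mu^1}(u,v)\,L_{\mu^2}(u,-v).
\end{equation}
In particular, the multiplicity of $\Lambda_\alpha$ in $\CC(\IC(\cO_\lambda,\cE))$ is the coefficient of $m_\alpha$ in $s_{\nu'}(u^2)L_{\mu^1}(u)L_{\mu^2}(u)$.
\end{theorem}

\subsection{Proof of Theorems~\ref{main} and~\ref{char}}
Let $\cG$ be a $J$-equivariant complex, constructible for our stratification. Choose coprime polynomials $f_+\in X^\alpha$ and $f_-\in X^\beta$. Let $t\in J_{f_+f_-}$ be $\pm1$ on the roots of $f_\pm$, and let $\cG(\alpha,\beta)$ be the alternating trace of $t$ on the stalk at $f_+f_-$. Put
\[
\st_J\cG=\sum_{\alpha,\beta}\cG(\alpha,\beta)\,m_\alpha(u)m_\beta(v).
\]

\begin{proposition}\label{key}
For $\cF\in\Perv_K(\cN_1)$ we have $\ch\cF=(\mathsf S\otimes\mathsf S)\st_J\cG_\cF$. In particular $c_{\alpha,\emptyset}(\cF)=\dim\Phi_\alpha(\cG_\cF)$.
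\end{proposition}

\begin{proof}
Both $\fp^g\subset\fp$ and $K^g\subset K$ have codimension $pq$. The Lefschetz formula for the involution $g$, applied to \eqref{FT}, gives
\[
\tau_g(\fF\cF)(y)=(-1)^{\dim\fp}\int_{x\in\fp^g,\ \on{Re}\langle x,y\rangle\le0}\tau_g\cF\,d\chi_c\qquad(y\in\fp^g).
\]
So $\tau_g(\fF\cF)$ is $(-1)^{pq}$ times the Fourier transform of $\tau_g\cF$ on $\fp^g$. The function $\tau_g\cF$ is the difference of the Euler characteristics of two conic complexes, the $g$-eigenparts of $\cF|_{\fp^g}$. Hence $\Lambda_\alpha\times\Lambda_\beta$ has multiplicity $(-1)^{pq}c_{\alpha,\beta}(\cF)$ in $\CC(\tau_g\fF\cF)$.

At a generic point of $\Lambda_\alpha\times\Lambda_\beta$, the two components of $y$ are regular and have disjoint spectra. So $y$ is regular in $\fp$, and $g$ corresponds to the element $t$ above. Near $y$, the function $\tau_g\fF\cF$ is therefore $(-1)^{\dim K}$ times the pull-back of the trace function of $t$ on $\cG_\cF$. The pull-back is along the map $\fp^g\to X_p\times X_q$, which is smooth at $y$ of relative dimension $\dim K^g$. It multiplies microlocal multiplicities by $(-1)^{\dim K^g}$. The signs $(-1)^{pq}$ and $(-1)^{\dim K+\dim K^g}$ cancel, and the result follows from \eqref{conormal} and Lemma~\ref{index}.
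\end{proof}

Fix a triple. By \eqref{input}, $\cA(\nu;\mu^1,\mu^2)=\fF\cF$ for a simple sheaf $\cF=\IC(\cO_{\lambda^0},\cE^0)$. Then $\cG_\cF$ is the sheaf \eqref{G}. Its stalk at $f$ is a sum over the factorizations $f=f_0^2f_1f_2$, so
\[
\st_J\cG_\cF=\st\IC(\rho_\nu)(u^2,v^2)\cdot\st\IC(D_{\mu^1})(u,v)\cdot\st\IC(D_{\mu^2})(u,-v).
\]
The stalk of $\IC(\rho_\nu)$ on $X^\alpha$ is $\rho_\nu^{S_\alpha}[m]$. Hence $\st\IC(\rho_\nu)=(-1)^ms_\nu=\mathsf Ss_{\nu'}$. By Lemmas~\ref{nichols} and~\ref{index}, $\st\IC(D_\mu)=\mathsf SL_\mu$. The three substitutions of variables intertwine $\mathsf S$ with $\mathsf S\otimes\mathsf S$, as one sees on power sums. So Proposition~\ref{key} shows that $\ch\cF$ is the right side of \eqref{chformula}.

It remains to show that $(\lambda^0,\cE^0)$ is the pair $(\lambda,\cE)$ of \eqref{match}. Set $v=0$. By \eqref{hw}, the character becomes $m_\lambda$ plus lower terms. But $\CC(\cF)$ is $[\Lambda_{\lambda^0}]$ plus conormal varieties of smaller orbits. Hence $\lambda^0=\lambda$.

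Now take $g=g_i$. Let $\beta=(\lambda_i)$, and let $\alpha$ consist of the other parts of $\lambda$. In the product \eqref{chformula}, a monomial with exponents $\lambda$ arises only from the leading monomials of the three factors. So
\[
c_{\alpha,\beta}(\cF)=(-1)^{(\mu^2)'_i}.
\]
On the other hand, $\cO_\alpha\times\cO_\beta$ is open in $\bar\cO_\lambda\cap\fp^g$, because any larger orbit of $K^g$ has Jordan type $\rhd\lambda$. On this open set $\tau_g\cF$ equals $(-1)^{\dim\cO_\lambda}\cE^0(g_i)$. Thus $c_{\alpha,\beta}(\cF)=(-1)^d\cE^0(g_i)$, where
\begin{align*}
d&=\dim\cO_\lambda-\dim\cO_\alpha-\dim\cO_\beta=\lambda_i(N-\lambda_i)-\sum_{k\ne i}\min(\lambda_i,\lambda_k)\\
&\equiv N\lambda_i-\sum_k\min(\lambda_i,\lambda_k)=\sum_{j\le\lambda_i}(N-\lambda'_j)\pmod2 .
\end{align*}
So $\cE^0=\cE$. Since \eqref{match} is a bijection, both theorems are proved.\qed

\subsection{The special orthogonal group}
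We first fix the labels $\I,\II$ for $N=2n$. They name the two families of Lagrangian subspaces of $V$, represented by the subspaces $V_n^\omega$ of \cite[\S3]{CVX}. If all parts of $\lambda$ are even, let $\cO_\lambda^\omega$ be the set of $x\in\cO_\lambda$ for which the Lagrangian $\sum_jx^j\ker x^{2j}$ lies in the family $\omega$. Let $\kappa^\omega$ be a $K$-conjugate of $\kappa$ for which the Lagrangians $hV_{h^2}$, $h\in X_n$, lie in the family $\omega$.

The module $V_{\mu,\mu}$ is the sum of spaces $c\otimes D_\mu\otimes D_\mu$, where $c$ runs over the colourings of the strands by $1,2$ with $|\mu|$ strands of each colour. If $c_i\ne c_{i+1}$, then $T_i$ exchanges these two colours. Otherwise $T_i$ acts on the tensor factor of colour $c_i$. Let $\bar c$ be the opposite colouring. The involution
\[
c\otimes d\otimes d'\mapsto\bar c\otimes d'\otimes d
\]
commutes with the braid group and with the sign changes of determinant one. Let $V^+$ be its fixed space. The label $\omega$ on the summands of $V_{\mu,\mu}$ is left unspecified in \cite{CVX}. We give it to the summand that becomes $V^+$ under the splitting defined by $\kappa^\omega$.

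\begin{corollary}\label{so}
Let $(\lambda,\cE)$ and $(\nu;\mu^1,\mu^2)$ be related by \eqref{match}, and let $m=|\nu|$. The following hold for $\mathrm{SO}(N)$-equivariant sheaves.
\begin{enumerate}
\item If $\lambda$ has an odd part, then $\mu^1\ne\mu^2$ and
\[
\fF\,\IC(\cO_\lambda,\cE)\cong\IC(\fg_1^m,\cT(\nu;\mu^1,\mu^2)).
\]
\item If all parts of $\lambda$ are even, then $\mu^1=\mu^2=\mu$ and
\[
\fF\,\IC(\cO^\omega_\lambda,\cE)\cong\IC(\fg_1^m,\cT(\nu;\mu,\mu)^\omega).
\]
Here $\fg_1^m$ is replaced by $\fg_1^{n,\omega}$ if $\mu=\emptyset$.
\end{enumerate}
In particular, \cite[Conjecture 7.1]{CVX} holds.
\end{corollary}

\begin{proof}
The parts of $\lambda$ are all even exactly when every multiplicity in $\lambda'$ is even, that is, when $\mu^1=\mu^2$. So (1), and (2) up to the matching of labels, follow from Theorem~\ref{main} by restriction.

For the labels, choose $d\in D_\mu$ with $\Theta_{\mu'}d\ne0$. Divide the strands into blocks of sizes $2\mu'_i$, and let $c_0$ give colour $1$ to the first half of each block. Then
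\[
\Theta_{2\mu'}(c_0\otimes d\otimes d)=\sum_cc\otimes\Theta_{\mu'}d\otimes\Theta_{\mu'}d,
\]
where $c$ runs over the colourings that are balanced on each block. This is a non-zero vector of $V^+$.

The isometry $V_f\to W^\perp/W$ of \S\ref{ssec-triples} respects the families of Lagrangians. So the pull-back under $\kappa^\omega$ of the sheaf labelled $\omega$ is the direct image of $\IC(\rho_\nu)\boxtimes\IC(V^+)$ under $(f_0,f)\mapsto f_0^2f$. As above, its microlocal multiplicities are the coefficients of $s_{\nu'}(u^2)\sum_\alpha\dim(\Theta_\alpha V^+)m_\alpha$. The coefficient of $m_\lambda$ is positive. Hence the singular support contains a point $(x,y)\in\Lambda_\lambda^\circ$ with $y=\kappa^\omega(h^2)$ for some $h$. The Lagrangian attached to $x$ is the image of $h(y)$, so $x\in\cO^\omega_\lambda$. This proves (2).

The conjecture asserts, first, that the triples attached to the orbits of type $\lambda$ are those with $\lambda'=\nu\cup\nu\cup\mu^1\cup\mu^2$. This is \eqref{match}. (The strict inequality in the definition of $\Sigma_\lambda$ in \cite{CVX} must be read as allowing $|\mu^1|=|\mu^2|$ up to interchange, as the count of $\Sigma_\lambda$ given there requires.) It asserts, second, that for the trivial local system $|\nu|$ is maximal and the parts of $\mu^1$ and $\mu^2$ have opposite parities. Put $\epsilon_i=0$ in \eqref{inverse}. Then $i$ is a part of $\mu^1$ or $\mu^2$ only if $d_i$ is odd. In that case it is a part of $\mu^1$ if $i\equiv N\pmod 2$, and of $\mu^2$ otherwise.
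\end{proof}

\section{Stalks}\label{sec-stalks}

Write $P_\lambda(u)$ for the Hall--Littlewood function $P_\lambda(u;t)$ at $t=-1$. These functions, for all partitions $\lambda$, form a basis of the ring of symmetric functions.

\begin{theorem}\label{stalks}
For $\cF\in\Perv_K(\cN_1)$,
\[
\ch\cF=\sum_{\alpha,\beta}(-1)^{\dim\cO_\alpha+\dim\cO_\beta}\;\tau_g\cF(x_\alpha\oplus x_\beta)\;P_\alpha(u)P_\beta(v),
\]
where $x_\alpha\in\cO_\alpha$, $x_\beta\in\cO_\beta$, and $g$ is $1$ on the first summand and $-1$ on the second.
\end{theorem}

Every element of a component group is represented by such a $g$. So \eqref{chformula} determines the alternating sum of the stalk cohomology of $\IC(\cO_\lambda,\cE)$ at every point, as a virtual representation of the component group.

\begin{proof}
For a $K$-invariant function $\varphi$ on $\cN_1$ with $\CC(\varphi)=\sum c_\mu[\Lambda_\mu]$, put $\ch\varphi=\sum c_\mu m_\mu$. By multiplicativity it suffices to prove that
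\begin{equation}\label{HL}
\ch\varphi=\sum_\mu(-1)^{\dim\cO_\mu}\varphi(x_\mu)P_\mu .
\end{equation}
Fix a partition $\alpha$ of $N$ and distinct numbers $a_j$. For $t\ne0$ let $Z_t\subset\fp$ be the orbit of semisimple elements with eigenvalues $ta_j$ of multiplicity $\alpha_j$. Its dimension is $\binom N2-n(\alpha')$. Let $\psi_\alpha(x)=\chi(Z_t\cap B)$, where $B$ is a small ball around $x$ and $t$ is much smaller than its radius. We compute both sides of \eqref{HL} for $\psi_\alpha$.

By the specialization theorem \cite{Sa,Gi}, the cycle $(-1)^{\dim Z_t}\CC(\psi_\alpha)$ is the limit as $t\to0$ of the conormal bundles of the $Z_t$. Fix $(x,y)\in\Lambda^\circ_\mu$. A commuting pair $(x',y')$ near $(x,y)$ splits $V$ orthogonally into spaces of dimensions $\mu_i$, on each of which $x'$ is regular. The characteristic polynomials of $x'$ on these spaces define a map from the commuting variety, near $(x,y)$, to $\prod X_{\mu_i}$. It is a submersion of manifolds, since on each summand $y'$ can be any polynomial in $x'$.

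The variety $\Lambda_\mu$ is the fibre of this map over $(z^{\mu_i})_i$. The conormal bundle of $Z_t$ is the union of the fibres over the tuples of squarefree polynomials with product $\prod(z-ta_j)^{\alpha_j}$. Such tuples correspond to $0$--$1$ matrices with row sums $\mu$ and column sums $\alpha$. Therefore
\begin{equation}\label{chpsi}
\ch\psi_\alpha=(-1)^{\dim Z_t}e_\alpha .
\end{equation}

Next, let $\widetilde Z_t\subset\mathfrak{gl}(V)$ be the conjugacy class of $Z_t$. Let $\widetilde B$ be a small ball around $x=x_\mu$ that is stable under the adjoint involution $\iota$. Then $\psi_\alpha(x)$ is the Lefschetz number of $\iota$ on $\widetilde Z_t\cap\widetilde B$. Consider the variety of triples $(t,x',V_\bullet)$, where $V_\bullet$ is a flag of type $\alpha$ and $(x'-ta_j)V_j\subset V_{j-1}$. It is smooth over the $t$-line and proper over $\bC\times\mathfrak{gl}(V)$, and its fibre at $t\ne0$ is $\widetilde Z_t$. So $H^*(\widetilde Z_t\cap\widetilde B)$ is the cohomology of the Spaltenstein variety $\{V_\bullet\mid xV_j\subset V_{j-1}\}$, compatibly with the Chern classes of the bundles $V_j/V_{j-1}$.

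The Spaltenstein variety has an affine paving, and these Chern classes generate its cohomology \cite{BO}. On $\widetilde Z_t$ the bundles are the eigenbundles of $x'$, which $\iota$ carries to their duals. So $\iota$ acts on $H^{2k}$ by $(-1)^k$. Thus $\psi_\alpha(x_\mu)=g^\mu_\alpha(-1)$, where $g^\mu_\alpha(q)$ is the Hall polynomial that counts the points of the Spaltenstein variety over $\mathbb F_q$. By \cite[III (3.4)]{Mac},
\[
q^{-n(\alpha')}e_\alpha=\sum_\mu g_\alpha^\mu(q)\,q^{-n(\mu)}P_\mu(u;q^{-1}).
\]
Setting $q=-1$ and comparing with \eqref{chpsi} gives \eqref{HL} for $\psi_\alpha$. The $e_\alpha$ are linearly independent, so the $\psi_\alpha$ form a basis of the invariant functions.
\end{proof}

\begin{example}
Let $N=3$ and $\lambda=(2,1)$. The trivial local system corresponds to $(\emptyset;(1),(2))$. At $v=0$ its character is $e_1e_2=m_{21}+3m_{111}=P_{21}+P_{111}$. So the Fourier transform has generic rank $3$, and the stalk at the origin has Euler characteristic $1$. The triple $(\emptyset;(2,1),\emptyset)$ gives $L_{21}=m_{21}+2m_{111}=P_{21}$. Here the generic rank is $2$, and the stalk at the origin has Euler characteristic $0$.
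\end{example}

\section{The category of equivariant perverse sheaves}\label{sec-cat}

Let $t_1,\dots,t_N$ be the generators of $\{\pm1\}^N$. Let $\cY$ be the quotient of $\bC[\{\pm1\}^N\rtimes B_N]$ by the relations
\[
(\sigma_i-1)^2(1+t_it_{i+1})=0,\qquad(\sigma_i^2-1)(1-t_it_{i+1})=0 .
\]
It is a form of the Yokonuma--Hecke algebra; compare \cite{JP}. The elements $T_wt$, for $w\in S_N$ and $t\in\{\pm1\}^N$, span $\cY$. Its action on the modules induced from $\cH_k\otimes\cH_{N-k}$ gives a surjection onto $\bigoplus_k\on{Mat}_{\binom Nk}(\cH_k\otimes\cH_{N-k})$, which has dimension $2^NN!$. So this surjection is an isomorphism and the $T_wt$ form a basis.

Let $\alpha,\beta$ be compositions of $N$, and let $w$ be of minimal length in $S_\beta wS_\alpha$. Then $S_\alpha\cap w^{-1}S_\beta w=S_\gamma$ for a composition $\gamma$. For $t\in\{\pm1\}^N$ constant on the blocks of $\gamma$, define
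\[
\xi_{w,t}:\Theta_\alpha\cY\to\Theta_\beta\cY,\qquad b\mapsto\sum_dT_dT_w\,t\,b,
\]
where $d$ runs over the minimal representatives of $S_\beta/wS_\gamma w^{-1}$. Let $\cS_N\subset\on{End}(\bigoplus_\alpha\Theta_\alpha\cY)$ be the span of all these maps.

The double cosets correspond to matrices $(n_{ij})$ of non-negative integers with row sums $\alpha$ and column sums $\beta$, and $\gamma$ lists the non-zero entries row by row. So the $\xi_{w,t}$ are indexed by such matrices with a sign on each non-zero entry. They are linearly independent, because $\xi_{w,t}(\Theta_\alpha)$ is supported on the double coset of $w$ and its term of minimal length is $T_wt$.

\begin{theorem}\label{equiv}
The space $\cS_N$ is an algebra, and $\cF\mapsto\bigoplus_\alpha\Phi_\alpha(\cG_\cF)$ is an equivalence
\[
\Perv_{\mathrm O(N)}(\cN_1)\xrightarrow{\ \sim\ }\cS_N\text{-}\mathrm{mod}
\]
with the category of finite-dimensional modules.
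\end{theorem}

Tensoring with $\det$ corresponds to the involution $\xi_{w,t}\mapsto\det(t)\xi_{w,t}$. Consequently $\Perv_{\mathrm{SO}(N)}(\cN_1)$ is the category of modules over $\cS_N\rtimes\mathbb Z/2\mathbb Z$.

\subsection{Operators}
Write $\cC_N=\Perv_K(\cN_1)$, $\Phi_\alpha(\cF)=\Phi_\alpha(\cG_\cF)$ and $\Phi=\bigoplus_\alpha\Phi_\alpha$. By (a), the $J$-equivariant structure gives commuting involutions of $\Phi_\alpha$, one for each strand. We call them signs. By (b), braidings permute the signs. By (c), merges and splits intertwine the sign of a thick strand with the product of the signs of its two pieces.

Let $\mathbf A_N$ be the algebra of endomorphisms of the functor $\Phi$ generated by the projections to the $\Phi_\alpha$, the merges, the splits and the signs. It contains the braidings, by induction on thickness, since $R_{a,b}$ is the term $i=l=0$ of \eqref{bialg} for $(c,d)=(b,a)$.

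\begin{lemma}\label{ff}
The functor $\Phi:\cC_N\to\mathbf A_N\text{-}\mathrm{mod}$ is exact and fully faithful, and its image is closed under subquotients.
\end{lemma}

\begin{proof}
The functor is exact, and it is faithful by \S\ref{ssec-reg}. No non-zero subquotient of $\fF\cF$ vanishes on $\fp^{reg}$. So subobjects of $\cF$ correspond bijectively to $J$-stable subobjects of $\cG=\cG_\cF$. By Theorem~\ref{KS}, subobjects $\cG'\subset\cG$ correspond to families of subspaces stable under merges and splits; stability under inverse braidings is automatic in finite dimension.

Such a $\cG'$ is $J$-stable if and only if the family is stable under the signs. Indeed, everything is locally constant along strata, so $J$-stability can be tested near a real divisor $f$. There an element of $J_f$ induces a morphism $\cG'\to\cG/\cG'$. If this morphism is zero on all $\Phi_\beta$, then its image has zero characteristic cycle by Lemma~\ref{index}, so it vanishes.

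Thus $\Phi$ is bijective on subobjects. Applying this to graphs of module homomorphisms shows that $\Phi$ is full.
\end{proof}

For a signed matrix as above, define $\tilde\xi_{w,t}\in\mathbf A_N$ as the following composite $\Phi_\alpha\to\Phi_\beta$. Split the $i$-th strand into pieces $n_{ij}$ and apply the signs $t$. Reorder the pieces column by column, using the positive braid in which any two pieces cross at most once. Finally merge the pieces of each column.

\begin{lemma}\label{Q}
There is $Q\in\cC_N$ with $\Phi_\alpha(Q)=\Theta_\alpha\cY$ on which $\tilde\xi_{w,t}$ acts as $\xi_{w,t}$.
\end{lemma}

\begin{proof}
Regard the left regular module $\cY$ as a $K$-equivariant local system on $\fp^{rs}$. Its restriction to $K^0$ is a direct sum of the modules $L_{\chi_m}$ of \cite[\S2.3]{CVX}. By \cite[Theorem 3.6]{GVX}, in the form used in \cite[\S4.1]{CVX}, the intermediate extension of $L_{\chi_m}$ is the Fourier transform of a perverse sheaf on $\cN_1$. So there is $Q\in\cC_N$ with $\cG_Q=\IC(\cY)$.

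Now apply Lemma~\ref{nichols}. Splits become inclusions, and signs and braidings become left multiplications. The merge from a refinement $\delta$ of $\beta$ sends $\Theta_\delta b$ to $\Theta_\beta b$, so it is left multiplication by $\sum_dT_d$, with $d$ running over the minimal representatives of $S_\beta/S_\delta$.
\end{proof}

\begin{lemma}\label{one}
On $\cC_k$, every natural transformation $\Phi_{(k)}\to\Phi_\alpha$ is a linear combination of the maps $t\Delta_\alpha$. Here $\Delta_\alpha$ is the iterated split and $t\in\{\pm1\}^{\ell(\alpha)}$.
\end{lemma}

\begin{proof}
The open orbit $j:\cO_{(k)}\to\cN_1$ has stabilizer $\{\pm1\}$. So it is affine and carries two irreducible local systems $\cE_\pm$. Hence $P=j_!(\cE_+\oplus\cE_-)[\dim\cO_{(k)}]$ is perverse, and it is projective by adjunction.

By Proposition~\ref{key}, the exact functor $\Phi_{(k)}$ has dimension one on each $\IC(\cO_{(k)},\cE_\pm)$ and vanishes on the other simple objects. Choose a vector of $\Phi_{(k)}(P)$ that is non-zero in both simple quotients of $P$. It defines a map $\on{Hom}(P,-)\to\Phi_{(k)}$, which is an isomorphism on simple objects and hence on all objects. So the natural transformations form the space $\Phi_\alpha(P)$.

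By Theorem~\ref{stalks}, the dimension of $\Phi_\alpha(P)$ is the coefficient of $m_\alpha$ in $2P_{(k)}$. This coefficient is $2^{\ell(\alpha)}$, because $P_{(k)}(u;t)=\sum(1-t)^{\ell(\alpha)-1}m_\alpha$. The $2^{\ell(\alpha)}$ maps $t\Delta_\alpha$ are linearly independent by Lemma~\ref{Q}.
\end{proof}

\subsection{Proof of Theorem~\ref{equiv}}
We use induction on $N$. In particular, $\cC_k$ has enough projectives for $k<N$.

\begin{lemma}\label{local}
Let $k\le N$. A linear relation among words in merges, splits, braidings and signs that holds on $\cC_k$ also holds on $\cC_N$ after strands are added on the left and on the right.
\end{lemma}

\begin{proof}
We may assume $k<N$. Write $N=N_1+N_2+N_3$ with $N_2=k$, and choose disjoint discs $U_i$ with centres $c_i$. Let $\Omega\subset\prod\fp_{N_i}$ consist of the triples whose spectra lie in the $U_i$, and put $K'=\prod K_{N_i}$. Then $K\times^{K'}\Omega$ is open in $\fp$. So for $\cF\in\cC_N$, a shift $\cF'$ of $\fF\cF|_\Omega$ is perverse and $K'$-equivariant. Its singular support consists of commuting pairs $(x,y)$ with $x$ nilpotent.

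Such an $x$ is orthogonal to $y$ and to all block scalars. Hence $\cF'$ is locally constant along dilations centred at $(c_i)$ and along translations by block scalars \cite[\S5.4, \S5.5]{KaS}. The set $\Omega$ is star-shaped about $(c_i)$. So $\cF'$ extends to a conic perverse sheaf on $\prod\fp_{N_i}$ with nilpotent singular support. This extension is the Fourier transform of a $K'$-equivariant perverse sheaf $\cF''$ on the product of the nilpotent cones.

The simple equivariant perverse sheaves on that product are external products. By the K\"unneth formula for $\on{Ext}^1$, external products of projectives are projective. So $\cF''$ is a quotient of a direct sum of external products.

On $\prod X_{N_i}(U_i)$, the sections $\kappa(f_1f_2f_3)$ and $\bigoplus\kappa(f_i)$ are holomorphically conjugate. Thus the restriction of $\cG_\cF$ is a $J$-equivariant quotient of a sum of sheaves $\cG_{\cF_1}\boxtimes\cG_{\cF_2}\boxtimes\cG_{\cF_3}$. By (c), the relation holds on these sheaves, and hence on the quotient.
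\end{proof}

We claim that the $\tilde\xi_{w,t}$ span $\mathbf A_N$. The argument is modelled on the one for the Schur category in \cite{BEEO}. Their span contains the projections and is stable under precomposition with signs. It remains to precompose $\tilde\xi_{w,t}$ with a merge or a split.

Consider first a merge that produces the $i$-th strand of $\alpha$. Iterating \eqref{bialg} expresses this merge, followed by the split into pieces $n_{ij}$, as a sum over all ways of dividing the $i$-th row of the matrix into two rows. Each term consists of splits, a positive braid that interleaves the two new rows, and merges. Move these merges through the signs and the braid of $\tilde\xi_{w,t}$, and absorb them into the final merges. Pieces from the old $i$-th row did not cross each other in $\tilde\xi_{w,t}$, so any two pieces still cross at most once. Each term is therefore one of the $\tilde\xi$.

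Consider next a split that produces the strands $i$ and $i+1$ of $\alpha$. Factor the braid of $\tilde\xi_{w,t}$ as $R'R''$. Here $R''$ interleaves the pieces of rows $i$ and $i+1$ by columns, and in $R'$ the pieces $n_{ij}$ and $n_{i+1,j}$ stay adjacent. On these two rows, the composite of the splits, the signs and $R''$ starts from a single strand. By Lemmas~\ref{one} and~\ref{local}, it is a linear combination of iterated splits followed by signs.

By coassociativity, each such split first produces pieces $n_{ij}+n_{i+1,j}$ and then divides each of them in two. By associativity and naturality, the two halves can be merged again before $R'$ is applied. This leaves an endomorphism of each single strand $n_{ij}+n_{i+1,j}$. By the same two lemmas, it is a linear combination of the identity and the sign. The result is a linear combination of the $\tilde\xi$ attached to the matrix with rows $i$ and $i+1$ added. This proves the claim.

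By Lemma~\ref{Q} and the linear independence of the $\xi_{w,t}$, the algebra $\mathbf A_N$ acts faithfully on $\Phi(Q)$, with image $\cS_N$. So $\mathbf A_N\cong\cS_N$. Every finite-dimensional module is a subquotient of a direct sum of copies of the faithful module $\Phi(Q)$. The theorem now follows from Lemma~\ref{ff}.\qed

\begin{thebibliography}{CVX2}

\bibitem[BEEO]{BEEO} J. Brundan, I. Entova-Aizenbud, P. Etingof and V. Ostrik, \emph{Semisimplification of the category of tilting modules for $GL_n$}, Adv. Math. 375 (2020).

\bibitem[BO]{BO} J. Brundan and V. Ostrik, \emph{Cohomology of Spaltenstein varieties}, Transform. Groups 16 (2011).

\bibitem[Br]{Br} J.-L. Brylinski, \emph{Transformations canoniques, dualit\'e projective, th\'eorie de Lefschetz, transformations de Fourier et sommes trigonom\'etriques}, Ast\'erisque 140--141 (1986).

\bibitem[Ch]{Ch} T.-H. Chen, \emph{Geometric Langlands on the twistor $\mathbb P^1$ and relative derived Satake}, arXiv:2612.00877.

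\bibitem[CVX]{CVX} T.-H. Chen, K. Vilonen and T. Xue, \emph{Springer correspondence for the split symmetric pair in type $A$}, Compos. Math. 154 (2018), 2403--2425.

\bibitem[CVX1]{CVX1} T.-H. Chen, K. Vilonen and T. Xue, \emph{Springer correspondence, hyperelliptic curves, and cohomology of Fano varieties}, arXiv:1510.05986.

\bibitem[CVX2]{CVX2} T.-H. Chen, K. Vilonen and T. Xue, \emph{Hessenberg varieties, intersections of quadrics, and the Springer correspondence}, Trans. Amer. Math. Soc. 373 (2020), 2427--2461.

\bibitem[CY]{CY} T.-H. Chen and L. Yi, \emph{Singularities of orbit closures in loop spaces of symmetric varieties}, arXiv:2310.20006.

\bibitem[DJ]{DJ} R. Dipper and G. James, \emph{Representations of Hecke algebras of general linear groups}, Proc. London Math. Soc. 52 (1986).

\bibitem[Gi]{Gi} V. Ginzburg, \emph{Characteristic varieties and vanishing cycles}, Invent. Math. 84 (1986).

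\bibitem[GVX]{GVX} M. Grinberg, K. Vilonen and T. Xue, \emph{Nearby cycle sheaves for symmetric pairs}, arXiv:1805.02794.

\bibitem[JP]{JP} N. Jacon and L. Poulain d'Andecy, \emph{An isomorphism theorem for Yokonuma--Hecke algebras and applications to link invariants}, Math. Z. 283 (2016).

\bibitem[KS1]{KS1} M. Kapranov and V. Schechtman, \emph{Shuffle algebras and perverse sheaves}, arXiv:1904.09325.

\bibitem[KS2]{KS2} M. Kapranov and V. Schechtman, \emph{Parabolic induction and perverse sheaves on $\mathfrak h/W$}, arXiv:2006.04285.

\bibitem[KS3]{KS3} M. Kapranov and V. Schechtman, \emph{PROBs and perverse sheaves I. Symmetric products}, arXiv:2102.13321.

\bibitem[KaS]{KaS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem[LY]{LY} G. Lusztig and Z. Yun, \emph{$\mathbb Z/m$-graded Lie algebras and perverse sheaves, I, II}, Represent. Theory 21 (2017).

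\bibitem[Mac]{Mac} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford University Press, 1995.

\bibitem[Mau]{Mau} C. Mautner, \emph{A geometric Schur functor}, Selecta Math. 20 (2014).

\bibitem[McG]{McG} K. McGerty, \emph{Microlocal KZ functors and rational Cherednik algebras}, arXiv:1006.1599.

\bibitem[Sa]{Sa} C. Sabbah, \emph{Quelques remarques sur la g\'eom\'etrie des espaces conormaux}, Ast\'erisque 130 (1985).

\bibitem[VV]{VV} M. Varagnolo and E. Vasserot, \emph{On the decomposition matrices of the quantized Schur algebra}, Duke Math. J. 100 (1999).

\bibitem[VX1]{VX1} K. Vilonen and T. Xue, \emph{Character sheaves for classical symmetric pairs}, with an appendix by D. Stanton, arXiv:1806.02506.

\bibitem[VX2]{VX2} K. Vilonen and T. Xue, \emph{Character sheaves for symmetric pairs: special linear groups}, arXiv:2110.13451.

\end{thebibliography}

\end{document}
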